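\documentclass[a4paper,10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Lip}{Lip}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}
\newtheorem*{remarks}{Remarks}

\begin{document}

\title[Uniqueness in law for semilinear SPDE]
{The Optimal H\"older Exponent for Uniqueness in Law of Semilinear
Stochastic Partial Differential Equations with Multiplicative Noise}
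\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study semilinear parabolic equations in a Hilbert space, driven by a
cylindrical Wiener process, whose noise coefficient is uniformly elliptic
and H\"older continuous. If the eigenvalues of the linear part grow like
$k^{1/\kappa}$, $0<\kappa<1$, then uniqueness in law holds for all such
coefficients if and only if the H\"older exponent exceeds $\kappa$. For the
heat equation on an interval the threshold is $\frac12$, whereas the known
sufficient condition was an exponent above $\frac34$. In particular, the
uniqueness theorem of Stroock and Varadhan fails for parabolic equations,
even for a scalar noise coefficient. The positive result rests on a
dimension-free Hilbert--Schmidt estimate for the second derivative of the
transition semigroup.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the semilinear stochastic partial differential
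equation (SPDE)
\begin{align}\label{eq:SPDE}
\begin{split}
\dd X(t)+[AX(t)+F(X(t))]\dd t&=G(X(t))\dd W(t),\quad 0\le t\le T,\\
X(0)&=x_0,
\end{split}
\end{align}
in a separable Hilbert space $H$. Here $W$ is a cylindrical Wiener process
on $H$, and $A$ is self-adjoint and positive definite with compact inverse.
In this introduction we assume that its eigenvalues satisfy
$\lambda_k\asymp k^{1/\kappa}$ with $0<\kappa<1$. The guiding example is the
heat equation with space-time white noise, where $H=L^2(0,1)$, $-A$ is the
Dirichlet Laplacian and $\kappa=\frac12$. The square of the Dirichlet
Laplacian on a smooth bounded domain in $\R^d$, $d\le3$, has
$\kappa=\frac d4$.

Kruse and Larsson \cite{KL} find the optimal regularity of the mild solution
under Lipschitz conditions. With $\dot H^s=D(A^{s/2})$ and $0\le r<1$, their
drift takes values in $\dot H^{-1+r}$, their noise coefficient is
Hilbert--Schmidt into $\dot H^r$, and the solution lies in $\dot H^{1+r}$.
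We use the same scale of spaces with $r\in(-1,0)$, which accommodates white
noise, and ask how regular the coefficients have to be for the equation to
determine its solution.

In finite dimensions the classical answer is due to Stroock and Varadhan
\cite{SV}: a bounded, continuous and uniformly elliptic noise coefficient
gives uniqueness in law. Several counterparts for \eqref{eq:SPDE} are known.
Zambotti \cite{Z} and Athreya, Bass, Gordina and Perkins \cite{ABGP} perturb
an Ornstein--Uhlenbeck operator and impose summability conditions on the
variable part of the coefficient. Bass and Perkins \cite{BP} treat the heat
equation with coefficients that are H\"older continuous with respect to a
weak norm. For general elliptic coefficients that are $\beta$-H\"older
continuous on $H$, the best result we know is that of Han
\cite[Th.~1.1]{Han1}. It requires $\beta>\frac{1+\kappa}2$, that is,
$\beta>\frac34$ for the heat equation.

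We determine the exact threshold. Consider all bounded maps
$G\colon H\to L(H)$ which are $\beta$-H\"older continuous in the operator
norm and for which $GG^*$ is uniformly positive definite. Theorem
\ref{th:opt} shows that
\[
\text{uniqueness in law holds for every such }G
\quad\Longleftrightarrow\quad \beta>\kappa .
\]
In the border case $\beta=\kappa$ we construct a diagonal coefficient,
uniformly as close to the identity as we wish, for which uniqueness fails
with $F=0$ and every initial value. For $\beta<\kappa$ the coefficient can
be a multiple of the identity. Thus, for each $\beta<\frac12$ there is a
$\beta$-H\"older function $g\colon L^2(0,1)\to[1,2]$ such that
\begin{align}\label{eq:scalar}
\partial_tu=\partial_y^2u+g(u(t,\cdot))\,\dot W,\qquad u(0,\cdot)=0,
\end{align}
has two solutions with different laws. We are not aware of an earlier
example of nonuniqueness in law for \eqref{eq:SPDE} with $F=0$ and a
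continuous, uniformly elliptic $G$.

The threshold has a simple heuristic explanation. About $\lambda^\kappa$
modes have eigenvalues of order $\lambda$. Their empirical variance reveals
a change of order $\lambda^{-\kappa/2}$ in the noise intensity, and such a
change displaces them by $\lambda^{-1/2}$ in $H$. A $\beta$-H\"older
coefficient can respond to this displacement by a change of order
$\lambda^{-\beta/2}$. If $\beta\le\kappa$, the response is as large as its
cause, and information can enter the equation from infinite frequency.

For $\beta>\kappa$ we prove a second order estimate for the transition
semigroup. The first observation is that a weighted Hilbert--Schmidt norm of
the Hessian is almost nonincreasing over short times, with an error that
involves only the Lipschitz constant of the coefficients (Lemma
\ref{lem:second}). We then pass through a sequence of increasingly accurate
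Lipschitz approximations and show that the losses are summable (Theorem
\ref{th:reg}). The estimate also gives the strong Feller property and a weak
order of convergence for a fully discrete scheme. For smooth coefficients,
estimates of this type are the basis of the weak error analysis in
\cite{BD}.

Much related work concerns coefficients that act pointwise, as in
$g(u(t,y))\dot W$. Without ellipticity, pathwise uniqueness then holds for
$\beta>\frac34$ \cite{MP} and for $\beta=\frac34$ \cite{LXY}, and uniqueness
in law can fail for $\beta<\frac34$ \cite{MMP}. With ellipticity, Han
recently proved uniqueness in law for $\beta>\frac23$ \cite{Han2} and then
for every $\beta>0$ \cite{Han3}. Equation \eqref{eq:scalar} shows that the
last result depends on the pointwise structure. For singular drifts with
additive noise we refer to \cite{P}.

The remainder of the paper has four sections. Section \ref{sec:prelim}
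contains the assumptions and a standard compactness lemma. The regularity
estimate is proved in Section \ref{sec:reg}, and uniqueness and its
consequences are derived in Section \ref{sec:uniq}. Section \ref{sec:opt}
presents the examples which show that the exponent is optimal.

\section{Preliminaries}\label{sec:prelim}

We first fix the notation. The real separable Hilbert space $H$ has inner
product $(\cdot,\cdot)$ and norm $\|\cdot\|$. The operator norm is also
written $\|\cdot\|$, and $\|\cdot\|_{\HS}$ is the Hilbert--Schmidt norm. Let
$(e_k)_{k\ge1}$ be an orthonormal basis with $Ae_k=\lambda_ke_k$ and
$0<\lambda_1\le\lambda_2\le\dots\to\infty$. We write $\Pi_n$ for the
orthogonal projection onto $H_n=\operatorname{span}(e_1,\dots,e_n)$. For
$s\in\R$ the space $\dot H^s$ has the norm $\|x\|_s=\|A^{s/2}x\|$. The
semigroup $E(t)=\ee^{-tA}$ satisfies
\begin{align}\label{eq:smooth}
\|A^\rho E(t)\|\le t^{-\rho},\qquad \|A^{-\rho}(E(t)-I)\|\le t^\rho,
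\qquad 0\le\rho\le1,\ t>0.
\end{align}

Fix $T>0$. A \emph{solution} of \eqref{eq:SPDE} consists of a probability
space with a normal filtration $(\F_t)$, a cylindrical $(\F_t)$-Wiener
process $W$ on $H$, and a continuous adapted $H$-valued process $X$ with
\[
X(t)=E(t)x_0-\int_0^tE(t-s)F(X(s))\dd s+\int_0^tE(t-s)G(X(s))\dd W(s).
\]
\emph{Uniqueness in law} means that all solutions with the same $x_0\in H$
have the same law on $C([0,T];H)$.

Let $\theta\in(0,1)$ and $\beta\in(0,1]$. For $v\in\dot H^{-1-\theta}$ and
$\Gamma\in L(H)$ we set
\[
|(v,\Gamma)|_\theta
=\big(\|v\|_{-1-\theta}^2+\|A^{-\theta/2}\Gamma\|_{\HS}^2\big)^{1/2}
\in[0,\infty].
\]
We combine $F\colon H\to\dot H^{-1-\theta}$ and $G\colon H\to L(H)$ into the
pair $c(x)=(F(x),G(x))$.

\begin{assumption}\label{as:A}
There is $\theta_0\in(0,1)$ with $\sum_k\lambda_k^{-\theta_0}<\infty$.
\end{assumption}

\begin{assumption}\label{as:ell}
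There is $\nu\in(0,1]$ such that $\|G(x)\|\le\nu^{-1}$ and
$(G(x)v,v)\ge\nu\|v\|^2$ for all $x,v\in H$.
\end{assumption}

\begin{assumption}\label{as:hol}
There is $K>0$ such that $|c(x)-c(y)|_\theta\le K\|x-y\|^\beta$ whenever
$\|x-y\|\le1$.
\end{assumption}

Our goal is uniqueness in law under the condition $\beta>\theta$.

\begin{remarks}
1. Subdividing a segment, we obtain from Assumption \ref{as:hol} that
\begin{align}\label{eq:hol}
|c(x)-c(y)|_\theta\le K(\|x-y\|^\beta+\|x-y\|)\quad\text{for all }x,y\in H.
\end{align}
In particular, $\|F(x)\|_{-1-\theta}\le K_1(1+\|x\|)$ for some $K_1$.

2. The condition on $G$ in Assumption \ref{as:hol} holds if
$\sum_k\lambda_k^{-\theta}<\infty$ and
$\sup_k\|(G(x)-G(y))^*e_k\|\le C\|x-y\|^\beta$. The latter follows from
H\"older continuity in the operator norm, and also from the H\"older
condition in \cite[Th.~1.1]{Han1}. That theorem allows time dependent and
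unbounded $G$, which we do not consider.

3. If $\|G(x)-G(y)\|_{\HS}\le C\|x-y\|^\beta$ and $F$ is $\beta$-H\"older
continuous into $\dot H^{-1}$, then $\theta$ can be taken arbitrarily small,
and every $\beta>0$ is covered.
\end{remarks}

We call a continuous adapted $H$-valued process $Y$ \emph{admissible}, with
coefficients $(f,\Phi)$, if
\[
Y(t)=E(t)x_0-\int_0^tE(t-s)f(s)\dd s+\int_0^tE(t-s)\Phi(s)\dd W(s),
\]
where $f$ and $\Phi$ are progressively measurable, $\|\Phi(t)\|\le\nu^{-1}$,
and
\[
\|f(t)\|_{-1-\theta}\le K_1\Big(1+\sup_{s\le t}\|Y(s)\|\Big).
\]
Solutions are admissible. So is the process $Y_{n,\tau}$, $0<\tau\le T$,
which is defined step by step through
\begin{align}\label{eq:scheme}
(f,\Phi)(t)=c\big(\Pi_nY_{n,\tau}(\underline t)\big),\qquad
\underline t=\tau\lfloor t/\tau\rfloor .
\end{align}
Its projection $\Pi_nY_{n,\tau}$ is a spectral Galerkin exponential Euler
scheme. The following lemma is a version of the usual compactness method,
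see \cite{GG} and \cite[Ch.~8]{DZ}.

\begin{lemma}\label{lem:comp}
Let Assumptions \ref{as:A} and \ref{as:hol} hold, and let
$\sup_x\|G(x)\|\le\nu^{-1}$. Fix $x_0\in H$, $p\ge2$ and
$0<\gamma<1-\max(\theta,\theta_0)$.

(i) There is $C$ such that every admissible $Y$ satisfies
$\E\sup_t\|Y(t)\|^p\le C$ and, with $\bar Y(t)=Y(t)-E(t)x_0$,
\begin{align}\label{eq:apriori}
\|\bar Y(t)\|_{L^p(\Omega;\dot H^\gamma)}\le C,\qquad
\|\bar Y(t)-\bar Y(s)\|_{L^p(\Omega;H)}\le C|t-s|^{\gamma/2}.
\end{align}

(ii) Let $Y_m$ be admissible with coefficients $(f_m,\Phi_m)$. Suppose that,
for each $k$,
\[
\E\int_0^T\big(|(f_m-F(Y_m),e_k)|+\|(\Phi_m-G(Y_m))^*e_k\|\big)\dd t\to0
\quad\text{as }m\to\infty.
\]
Then a subsequence converges in law in $C([0,T];H)$ to a solution of
\eqref{eq:SPDE}.

(iii) Part (ii) applies to $Y_{m,T/m}$. In particular, a solution exists.
\end{lemma}

\begin{proof}
By \eqref{eq:smooth},
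\[
\|A^{\gamma/2}E(t)\Phi\|_{\HS}\le Ct^{-\frac{\gamma+\theta_0}2},\qquad
\|E(t)f\|_\gamma\le t^{-\frac{1+\theta+\gamma}2}\|f\|_{-1-\theta}.
\]
The first kernel is square integrable on $(0,T)$ and the second is
integrable. Burkholder's inequality and \eqref{eq:smooth} give
\eqref{eq:apriori} for the stochastic convolution $Z$, and Kolmogorov's
theorem bounds the moments of $\sup_t\|Z(t)\|$. The weakly singular Gronwall
lemma gives $\sup_t\|Y(t)\|\le C(1+\sup_t\|Z(t)\|)$ pathwise. Hence $f$ is
bounded in $L^p(\Omega;\dot H^{-1-\theta})$, and \eqref{eq:apriori} follows
for the deterministic convolution as well.

By interpolation in \eqref{eq:apriori} and Kolmogorov's theorem, the
processes $\bar Y_m$ are bounded in probability in a H\"older space of
$\dot H^{\gamma/2}$-valued functions. So the laws of $Y_m$ are tight. The
maps $(F(\cdot),e_k)$ and $G(\cdot)^*e_k$ are continuous and grow at most
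linearly. By (i) and the hypothesis, for any limit $X$ the processes
\[
(X(t)-x_0,e_k)+\int_0^t\big(\lambda_k(X,e_k)+(F(X),e_k)\big)\dd s
\]
are therefore martingales with covariations
$\int_0^t(G(X)^*e_k,G(X)^*e_l)\dd s$. The martingale representation theorem
\cite[Th.~8.2]{DZ}, applied in $\dot H^{-2}$, and variation of constants in
each coordinate prove (ii).

Finally, \eqref{eq:apriori} shows that
$\sup_t\E\|Y_{n,\tau}(t)-\Pi_nY_{n,\tau}(\underline t)\|\to0$ as
$n\to\infty$ and $\tau\to0$. Together with \eqref{eq:hol} this gives (iii).
\end{proof}

\section{Regularity of the transition semigroup}\label{sec:reg}

In this section we work in $V=H_n$ and prove estimates that do not depend on
$n$. Let
\[
\mathcal K=\{\Gamma\in L(H,V):\ \|\Gamma\|\le\nu^{-1},\
(\Gamma v,v)\ge\nu\|v\|^2\text{ for all }v\in V\}.
\]
This set is closed and convex, and $\Gamma\Gamma^*\ge\nu^2I$ on $V$ for
$\Gamma\in\mathcal K$. A \emph{smooth pair} is a $C^\infty$ map
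$(b,\sigma)\colon V\to V\times\mathcal K$ whose derivatives of each order
$\ge1$ are bounded. Its Lipschitz constant is taken from $\|\cdot\|$ to
$|\cdot|_\theta$. It defines the stochastic differential equation
\[
\dd\xi+[A\xi+b(\xi)]\dd t=\sigma(\xi)\dd W,\qquad \xi(0)=x\in V,
\]
with semigroup $P_t\psi(x)=\E\psi(\xi(t))$ and generator
\[
\cL\psi(x)=-(Ax+b(x),D\psi(x))
+\tfrac12\Tr\big(\sigma(x)\sigma(x)^*D^2\psi(x)\big).
\]
It is classical that $P_t$ preserves $C_b^\infty(V)$, with derivative bounds
that are locally uniform in $t$, and that
$\partial_tP_t\psi=\cL P_t\psi$. On vector valued functions $P_t$ and $\cL$
act componentwise.

We measure regularity by the seminorm
\[
[\psi]=\max\Big\{\sup_x\|D\psi(x)\|_{1+\theta},\
\sup_x\|A^{\theta/2}D^2\psi(x)\|_{\HS}\Big\}
\]
and abbreviate $\alpha=1+\frac\theta2$.

\begin{theorem}[Dimension-free regularity]\label{th:reg}
Let $0<\theta<\beta\le1$ and $\Lambda>0$. Let $c_j$, $j\ge0$, be smooth
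pairs with semigroups $P^j_t$, and suppose that
\begin{align}\label{eq:chain}
\Lip(c_j)\le\Lambda2^{(1-\beta)j},\qquad
\sup_x|c_{j+1}(x)-c_j(x)|_\theta\le\Lambda2^{-\beta(j+1)}.
\end{align}
Then there are $J$ and $C$, depending only on
$\theta,\beta,\nu,\Lambda,T$, such that
\begin{align}\label{eq:main}
[P^j_t\psi]\le C[\psi],\qquad [P^j_t\psi]\le Ct^{-\alpha}\|\psi\|_\infty
\end{align}
for all $j\ge J$, $0<t\le T$ and $\psi\in C_b^\infty(V)$.
\end{theorem}

We prepare the proof with three lemmas. Until its last step, constants
depend only on $\theta$ and $\nu$. The first lemma explains the choice of
the seminorm.

\begin{lemma}\label{lem:pair}
Let $v\in V$, $\Gamma,\Gamma_1\in L(H,V)$ and $\|\Gamma_1\|\le2\nu^{-1}$.
Then, at every point of $V$,
\begin{align}\label{eq:pair1}
|(v,D\psi)|+|\Tr(\Gamma\Gamma_1^*D^2\psi)|\le C|(v,\Gamma)|_\theta[\psi].
\end{align}
If $\|\Gamma_1\|,\|\Gamma_2\|\le\nu^{-1}$, then also
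\begin{align}\label{eq:pair2}
|(v,D\psi)|+|\Tr((\Gamma_1\Gamma_1^*-\Gamma_2\Gamma_2^*)D^2\psi)|
\le C|(v,\Gamma_1-\Gamma_2)|_\theta[\psi].
\end{align}
\end{lemma}

\begin{proof}
The trace in \eqref{eq:pair1} equals
$\Tr(A^{-\theta/2}\Gamma\Gamma_1^*D^2\psi A^{\theta/2})$, so the
Cauchy--Schwarz inequality gives \eqref{eq:pair1}. Since $D^2\psi$ is
symmetric, the trace in \eqref{eq:pair2} equals
$\Tr((\Gamma_1-\Gamma_2)(\Gamma_1+\Gamma_2)^*D^2\psi)$.
\end{proof}

The next lemma contains two familiar gradient estimates. For us it is
essential that they hold in the Hilbert--Schmidt norm for vector valued
functions.

\begin{lemma}\label{lem:first}
There are $\ell_1>0$ and $C$ with the following property. If a smooth pair
has Lipschitz constant at most $L$ and $\ell:=Lt^{(1-\theta)/2}\le\ell_1$,
then, for $\Psi\in C_b^\infty(V;\R^m)$ and any $m$,
\begin{align}
\sup_x\|DP_t\Psi(x)\|_{\HS}&\le(1+C\ell)\sup_x\|D\Psi(x)\|_{\HS},
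\label{eq:g1}\\
\sup_x\|DP_t\Psi(x)\|_{\HS}&\le Ct^{-1/2}\sup_x|\Psi(x)|.\label{eq:g2}
\end{align}
\end{lemma}

\begin{proof}
The derivative $\eta$ of $\xi$ with respect to $x$ in the direction $h$
solves
\[
\eta(s)=E(s)h-\int_0^sE(s-r)Db(\xi)\eta\dd r
+\int_0^sE(s-r)\big(D\sigma(\xi)\eta\big)\dd W(r).
\]
By \eqref{eq:smooth} and the It\^o isometry, the finite number
$\bar\eta=\sup_{s\le t}\|\eta(s)\|_{L^2(\Omega;V)}$ satisfies
\[
\bar\eta\le\|h\|+L\bar\eta\int_0^tr^{-\frac{1+\theta}2}\dd r
+L\bar\eta\Big(\int_0^tr^{-\theta}\dd r\Big)^{1/2}
\le\|h\|+C\ell\bar\eta .
\]
For small $\ell_1$ we get $\bar\eta\le(1+C\ell)\|h\|\le2\|h\|$. For scalar
$\psi$, the chain rule and the Bismut--Elworthy--Li formula \cite{EL} give
\begin{align*}
(DP_t\psi(x),h)&=\E\big(D\psi(\xi(t)),\eta(t)\big)\\
&=\frac1t\E\Big[\psi(\xi(t))
\int_0^t\big(\sigma^*(\sigma\sigma^*)^{-1}(\xi)\,\eta,\dd W\big)\Big].
\end{align*}
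Here $\|\sigma^*(\sigma\sigma^*)^{-1}\|\le\nu^{-1}$. We apply the
Cauchy--Schwarz inequality to both expressions and take the supremum over
$\|h\|=1$. This yields the pointwise bounds
\[
\|DP_t\psi\|^2\le(1+C\ell)^2P_t(\|D\psi\|^2),\qquad
\|DP_t\psi\|^2\le\frac4{\nu^2t}P_t(\psi^2).
\]
Summing them over the components of $\Psi$ proves the lemma.
\end{proof}

We now estimate second derivatives without differentiating the coefficients
twice.

\begin{lemma}\label{lem:second}
There are $C_0\ge1$ and $0<\ell_0\le1/C_0$ with the following property. If a
smooth pair has Lipschitz constant at most $L$ and
$\ell:=Lt^{(1-\theta)/2}\le\ell_0$, then, for $\psi\in C_b^\infty(V)$,
\begin{align}
[P_t\psi]&\le(1+C_0\ell)[\psi],\label{eq:h1}\\
[P_t\psi]&\le C_0t^{-\alpha}\|\psi\|_\infty.\label{eq:h2}
\end{align}
\end{lemma}

\begin{proof}
Let $\ell\le\ell_1$ and $u_s=P_s\psi$. Differentiation of the Kolmogorov
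equation gives $\partial_sDu_s=\cL Du_s-ADu_s+R_s$, where
\[
(R_s,h)=-(Db\,h,Du_s)+\Tr\big((D\sigma\,h)\sigma^*D^2u_s\big),\qquad h\in V.
\]
We have $R_s\in C_b^\infty(V;V)$, and $\sup_x\|R_s(x)\|\le CL[u_s]$ by
\eqref{eq:pair1}. It\^o's formula for $r\mapsto E(r)Du_{s-r}(\xi(r))$ shows
that, for $0\le s_0<s\le t$,
\begin{align}\label{eq:grad}
Du_s=P_{s-s_0}\big(E(s-s_0)Du_{s_0}\big)
+\int_{s_0}^sP_{s-r}\big(E(s-r)R_r\big)\dd r.
\end{align}
To obtain the first part of $[u_s]$ we apply $A^{(1+\theta)/2}$ to this
identity. To obtain the second part we apply $A^{\theta/2}$ and
differentiate in $x$. By \eqref{eq:smooth}, and in the second case also
\eqref{eq:g2}, the integral contributes in each case at most
\[
CL\int_{s_0}^s(s-r)^{-\frac{1+\theta}2}[u_r]\dd r .
\]

Take $s_0=0$. Since $\|E(s)\|\le1$, the first term in \eqref{eq:grad}
contributes at most $(1+C\ell)[\psi]$ by \eqref{eq:g1}. Hence
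\[
\sup_{s\le t}[u_s]\le(1+C\ell)[\psi]+C\ell\sup_{s\le t}[u_s].
\]
Next take $s_0=s/2$. By \eqref{eq:smooth} and \eqref{eq:g2} the first term
contributes at most
$Cs^{-(1+\theta)/2}\sup_x\|Du_{s/2}(x)\|\le Cs^{-\alpha}\|\psi\|_\infty$.
Hence
\[
\sup_{s\le t}s^\alpha[u_s]\le C\|\psi\|_\infty
+C\ell\sup_{s\le t}s^\alpha[u_s].
\]
Both suprema are finite. For small $\ell_0$ the last terms can be absorbed,
and the assertions follow.
\end{proof}

For the pair $c_j$, Lemma \ref{lem:second} covers only a time interval that
shrinks as $j$ grows. To keep a fixed interval we compare $P^j$ with
$P^{j-1}$. The kernel $t^{-\alpha}$ in this comparison is not integrable, so
we cut it off at the time $4^{-j}$ and use \eqref{eq:h1} on the remaining
piece.

\begin{proof}[Proof of Theorem \ref{th:reg}]
Set
\[
L_j=\Lambda2^{(1-\beta)j},\qquad \tau_j=4^{-j},\qquad
\eps_j=\Lambda2^{-(\beta-\theta)j},
\]
so that
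\begin{align}\label{eq:balance}
L_j\tau_j^{(1-\theta)/2}=\eps_j=\Lambda2^{-\beta j}\tau_j^{-\theta/2}.
\end{align}
The sequence $(\eps_j)$ is summable because $\beta>\theta$. Define the
nonincreasing sequence $(T_j)$ by $L_jT_j^{(1-\theta)/2}=\ell_0$. We take
$J$ so large that $\eps_J\le\ell_0/4$ and impose one more condition on $J$
below. For $j\ge J$,
\begin{align}\label{eq:ratio}
\tau_j/T_j=(\eps_j/\ell_0)^{2/(1-\theta)}\le\eps_j/\ell_0\le\tfrac14.
\end{align}
Let $S_j\ge C_0$ and $B_j\ge2$ be the smallest numbers such that
\[
[P^j_t\psi]\le S_jt^{-\alpha}\|\psi\|_\infty,\qquad
[P^j_t\psi]\le B_j[\psi]
\]
for all $0<t\le T_J$ and all $\psi$. They are finite by Lemma
\ref{lem:second} and the semigroup property, and $S_J=C_0$, $B_J=2$.

Fix $j>J$ and write $\tau=\tau_j$. For $\phi\in C_b^\infty(V)$ and
$\tau\le t\le T_J$, Duhamel's formula reads
\[
P^j_t\phi=P^j_\tau P^{j-1}_{t-\tau}\phi
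+\int_\tau^tP^j_s(\cL_j-\cL_{j-1})P^{j-1}_{t-s}\phi\dd s.
\]
The operator $\cL_j-\cL_{j-1}$ has bounded smooth coefficients, so it
preserves $C_b^\infty(V)$. We estimate the first term by \eqref{eq:h1} and
the integrand by \eqref{eq:pair2} and \eqref{eq:chain}. In view of
\eqref{eq:balance} we get
\begin{align}\label{eq:step}
[P^j_t\phi]\le(1+C_0\eps_j)[P^{j-1}_{t-\tau}\phi]
+C\eps_jS_j\tau^{\theta/2}\int_\tau^ts^{-\alpha}[P^{j-1}_{t-s}\phi]\dd s.
\end{align}

We first bound $S_j$. Let $\|\psi\|_\infty\le1$. If $t\le T_j$, then
$t^\alpha[P^j_t\psi]\le C_0\le S_{j-1}$. Now let $T_j\le t\le T_J$ and put
$\phi=P^j_\tau\psi$. We claim that
\[
[P^{j-1}_s\phi]\le2S_{j-1}(s\vee\tau)^{-\alpha},\qquad 0\le s\le T_J.
\]
For $s\ge\tau$ this holds even without the factor $2$, since
$\|\phi\|_\infty\le1$. For $s\le\tau$, Lemma \ref{lem:second} gives
$[P^{j-1}_s\phi]\le2[\phi]\le2C_0\tau^{-\alpha}$. We apply \eqref{eq:step}
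at the time $t'=t-\tau\ge\frac34t$. One of $s$ and $t'-s$ is at least
$t'/2$, so
\[
\int_\tau^{t'}s^{-\alpha}((t'-s)\vee\tau)^{-\alpha}\dd s
\le2\Big(\frac{t'}2\Big)^{-\alpha}\int_0^\infty(s\vee\tau)^{-\alpha}\dd s
\le Ct^{-\alpha}\tau^{-\theta/2}.
\]
Moreover, $(t-2\tau)^{-\alpha}\le(1+C\eps_j)t^{-\alpha}$ by
\eqref{eq:ratio}. Since $P^j_{t'}\phi=P^j_t\psi$, we conclude that
\[
S_j\le(1+C\eps_j)S_{j-1}+C\eps_jS_jS_{j-1}
\le S_{j-1}+C_1\eps_jS_jS_{j-1},
\]
where $C_1$ depends only on $\theta$ and $\nu$. Division by $S_jS_{j-1}$
gives
\[
S_j^{-1}\ge S_{j-1}^{-1}-C_1\eps_j .
\]
We now require that $C_1\sum_{j>J}\eps_j\le(2C_0)^{-1}$. Then $S_j\le2C_0$
for all $j\ge J$.

Next we bound $B_j$. For $t\le\tau$ we have $[P^j_t\phi]\le2[\phi]$. For
$t\ge\tau$ we insert $S_j\le2C_0$ in \eqref{eq:step}. Together this gives
$B_j\le(1+C\eps_j)B_{j-1}$, so $B_j\le B:=2\exp(C\sum_{i>J}\eps_i)$.

Finally, the semigroup property yields
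\[
[P^j_t\psi]\le B^{\lceil T/T_J\rceil}[\psi],\qquad
[P^j_t\psi]\le2C_0(t\wedge T_J)^{-\alpha}\|\psi\|_\infty,\qquad 0<t\le T.
\]
Since $J$ and $T_J$ depend only on $\theta,\beta,\nu,\Lambda$, this proves
\eqref{eq:main}.
\end{proof}

\section{Uniqueness in law}\label{sec:uniq}

We return to \eqref{eq:SPDE}. A \emph{cylinder function} has the form
$\varphi=\psi\circ\Pi_m$ with $\psi\in C_b^\infty(H_m)$. The seminorm
$[\varphi]$ of its restriction to $H_n$ is the same for all $n\ge m$.

\begin{theorem}[Uniqueness in law]\label{th:uniq}
Let Assumptions \ref{as:A}--\ref{as:hol} hold with $\beta>\theta$. Then, for
every $x_0\in H$, equation \eqref{eq:SPDE} has a solution $X^{x_0}$, and it
is unique in law. Moreover, there is $C=C(\theta,\beta,\nu,K,T)$ such that
the following holds for $0<t\le T$.

(i) If $\varphi$ is bounded and Borel and $u(x)=\E\varphi(X^x(t))$, then for
$x,h,h'\in H$,
\begin{align*}
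|u(x+h)-u(x)|&\le Ct^{-\alpha}\|\varphi\|_\infty\|h\|_{-1-\theta},\\
|u(x+h+h')-u(x+h)-u(x+h')+u(x)|
&\le Ct^{-\alpha}\|\varphi\|_\infty\|h\|_{-\theta}\|h'\|.
\end{align*}

(ii) If $Y$ is admissible with initial value $x_0$ and coefficients
$(f,\Phi)$, and $\varphi$ is a cylinder function, then
\[
|\E\varphi(Y(t))-\E\varphi(X^{x_0}(t))|
\le C[\varphi]\,\E\int_0^t|(f,\Phi)(s)-c(Y(s))|_\theta\dd s.
\]
\end{theorem}

The proof needs two lemmas. The first uses the standard approximation of
uniformly continuous maps by means of Kirszbraun's theorem
\cite[Ch.~1--2]{BL}. That theorem says that a Lipschitz map from a subset of
a Hilbert space into a Hilbert space extends to the whole space with the
same constant. Lipschitz approximations are also the starting point of the
coupling arguments in \cite{KS,Han1}.

\begin{lemma}\label{lem:approx}
For every $n$ there are smooth pairs $c_{n,j}$, $j\ge0$, on $H_n$ with
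\[
\Lip(c_{n,j})\le2K2^{(1-\beta)j},\qquad
\sup_{x\in H_n}|c_{n,j}(x)-\Pi_nc(x)|_\theta\le6K2^{-\beta j},
\]
where $\Pi_nc=(\Pi_nF,\Pi_nG)$. They satisfy \eqref{eq:chain} with
$\Lambda=18K$.
\end{lemma}

\begin{proof}
The space $H_n\times L(H,H_n)$ is a Hilbert space under $|\cdot|_\theta$,
and $\Pi_nc$ takes values in the closed convex subset
$H_n\times\mathcal K$. Let $r=2^{-j}$ and choose a maximal $r$-separated
subset of $H_n$. By \eqref{eq:hol} the restriction of $\Pi_nc$ to this set
has Lipschitz constant at most $2Kr^{\beta-1}$. We extend it to $H_n$ and
compose with the metric projection onto $H_n\times\mathcal K$. Every point
is within distance $r$ of the separated set, so the resulting map differs
from $\Pi_nc$ by at most $4Kr^\beta$. We convolve it with a smooth
probability density supported in the ball of radius $r$. This keeps the
values in $H_n\times\mathcal K$, preserves the Lipschitz bound, and adds at
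most $2Kr^\beta$ to the error.
\end{proof}

Fix a cylinder function $\varphi=\psi\circ\Pi_m$. For $n\ge\max(m,J)$ let
$P^{n,n}_t$ be the semigroup of $c_{n,n}$, and set
$u_n(t,x)=(P^{n,n}_t\varphi)(\Pi_nx)$. These functions do not depend on any
choice of solution.

\begin{lemma}\label{lem:compare}
If $\beta>\theta$, then for admissible $Y$ and $0\le s\le t\le T$,
\[
\limsup_{n\to\infty}\E\big|\E[\varphi(Y(t))\mid\F_s]-u_n(t-s,Y(s))\big|
\le C[\varphi]\,\E\int_s^t|(f,\Phi)-c(Y)|_\theta\dd r.
\]
\end{lemma}

\begin{proof}
Write $c_{n,n}=(b,\sigma)$. The process $\Pi_nY$ satisfies
\[
\dd\Pi_nY+[A\Pi_nY+\Pi_nf]\dd r=\Pi_n\Phi\dd W.
\]
By It\^o's formula and the Kolmogorov equation, $r\mapsto u_n(t-r,Y(r))$ has
the drift
\[
-(\Pi_nf-b,Du_n)
+\tfrac12\Tr\big((\Pi_n\Phi(\Pi_n\Phi)^*-\sigma\sigma^*)D^2u_n\big),
\]
with $b$ and $\sigma$ evaluated at $\Pi_nY(r)$. Its stochastic integral part
has a bounded integrand and is a martingale. By \eqref{eq:pair2}, Theorem
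\ref{th:reg} and Lemma \ref{lem:approx}, the modulus of the drift is at most
\[
C[\varphi]\big(|(f,\Phi)-c(Y)|_\theta+|c(Y)-c(\Pi_nY)|_\theta
+6K2^{-\beta n}\big).
\]
The last two terms tend to zero in $L^1(\Omega\times(0,T))$ by
\eqref{eq:hol}, Lemma \ref{lem:comp}\,(i) and dominated convergence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:uniq}]
Existence is Lemma \ref{lem:comp}\,(iii). For a solution $X$ the right-hand
side in Lemma \ref{lem:compare} vanishes. Hence, for
$0=t_0<\dots<t_l\le T$ and bounded Borel $\Theta$,
\begin{multline*}
\E\big[\Theta(X(t_0),\dots,X(t_{l-1}))\,\varphi(X(t_l))\big]\\
=\lim_{n\to\infty}\E\big[\Theta(X(t_0),\dots,X(t_{l-1}))\,
u_n(t_l-t_{l-1},X(t_{l-1}))\big].
\end{multline*}
Cylinder functions determine Borel measures on $H$. By induction on $l$, all
finite dimensional distributions of $X$ are determined by $x_0$. This proves
uniqueness in law, and it shows that $u_n(t,x)\to\E\varphi(X^x(t))$ for all
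$x$. Now (ii) is Lemma \ref{lem:compare} with $s=0$.

By the second estimate in \eqref{eq:main}, the functions $u_n(t,\cdot)$
satisfy the inequalities in (i). Passing to the limit gives (i) for cylinder
functions. Each left-hand side is the modulus of the integral of $\varphi$
against a finite signed measure on $H$. The total variation of such a
measure is the supremum of its integrals over cylinder functions bounded by
$1$. So (i) extends to bounded Borel functions.
\end{proof}

Part (ii) converts regularity of the paths into an order of convergence.

\begin{corollary}[Weak convergence]\label{cor:weak}
In the situation of Theorem \ref{th:uniq}, let
$0<\gamma<1-\max(\theta,\theta_0)$ and $x_0\in\dot H^\gamma$. Then there is
$C$ such that the scheme \eqref{eq:scheme} satisfies
\[
|\E\varphi(\Pi_nY_{n,\tau}(T))-\E\varphi(X^{x_0}(T))|
\le C[\varphi]\big(\tau^{\gamma/2}+\lambda_{n+1}^{-\gamma/2}\big)^\beta
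\]
for all $n$, $\tau$ and all cylinder functions $\varphi$.
\end{corollary}

\begin{proof}
Write $Y=Y_{n,\tau}$. By \eqref{eq:apriori} and \eqref{eq:smooth},
\[
\E\|Y(t)-\Pi_nY(\underline t)\|+\E\|Y(T)-\Pi_nY(T)\|
\le C\big(\tau^{\gamma/2}+\lambda_{n+1}^{-\gamma/2}\big).
\]
We combine this with Theorem \ref{th:uniq}\,(ii), \eqref{eq:hol}, Jensen's
inequality and the bound $\Lip(\varphi)\le C[\varphi]$.
\end{proof}

We do not claim that this order is optimal.

\section{Nonuniqueness and the optimal exponent}\label{sec:opt}

In this last section we assume that, for some $\kappa\in(0,1)$ and
$C_A\ge1$,
\begin{align}\label{eq:weyl}
C_A^{-1}k^{1/\kappa}\le\lambda_k\le C_Ak^{1/\kappa},\qquad k\ge1.
\end{align}
Then Assumption \ref{as:A} holds for every $\theta_0\in(\kappa,1)$. H\"older
continuity of $G$ now refers to the operator norm.

\begin{theorem}[Optimal exponent]\label{th:opt}
Assume \eqref{eq:weyl} and let $0<\eps\le1$.

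(i) Let $\kappa<\beta\le1$. Let $F\colon H\to\dot H^{-1-\kappa}$ and
$G\colon H\to L(H)$ be $\beta$-H\"older continuous, with
$\nu^2I\le GG^*\le\nu^{-2}I$. Then, for every $x_0\in H$, equation
\eqref{eq:SPDE} has a solution, and it is unique in law.

(ii) There is a $\kappa$-H\"older continuous $G\colon H\to L(H)$, diagonal
in the basis $(e_k)$ and with $I\le G\le(1+\eps)I$, such that for $F=0$ and
every $x_0\in H$ there are two solutions with different laws. It satisfies
Assumption \ref{as:hol} with $\beta=\theta$ for every $\theta\in(0,1)$.

(iii) For every $\beta\in(0,\kappa)$ there is a $\beta$-H\"older continuous
$g\colon H\to[1,1+\eps]$ such that for $G=gI$, $F=0$ and $x_0=0$ there are
two solutions with different laws.
\end{theorem}

By (ii), the condition $\beta>\theta$ in Theorem \ref{th:uniq} is sharp for
every $\theta$.

In both examples a block of modes stores one bit in its variance, and the
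coefficient copies this bit to the next lower block. The two solutions
correspond to the two values of the bit at infinite frequency. A similar
transmission of majorities through a hierarchy of scales underlies the
nonunique $g$-measures of Bramson and Kalikow \cite{BK}.

Let $M\ge36$ be an integer. Unless indicated otherwise, constants
$C,c_*>0$ depend only on $\kappa$ and $C_A$, and not on $M$. For $j\ge1$ we
set
\[
N_j=M^j,\quad I_j=\{N_j,\dots,2N_j-1\},\quad \mu_j=N_j^{1/\kappa},\quad
t_j=\mu_j^{-1/2}.
\]
Then $c_*\mu_j\le\lambda_k\le C\mu_j$ for $k\in I_j$, and
$t_{j+1}\le t_j/2$. Define
\[
q_j(x)=\frac1{N_j}\sum_{k\in I_j}2\lambda_k(x,e_k)^2,\qquad
w_j(s)=\frac1{N_j}\sum_{k\in I_j}2\lambda_k\ee^{-2\lambda_ks}.
\]
The function $w_j$ is a probability density on $(0,\infty)$, and
\begin{align}\label{eq:w}
w_j(s)\le C\mu_j\ee^{-c_*\mu_js},\qquad
\int_{t_j/2}^\infty w_j(s)\dd s\le CN_j^{-1}.
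\end{align}
The bit in block $j$ is read by
\[
\chi_j(x)=\chi\Big(\frac{q_j(x)-1}{\delta_j}\Big),\qquad
\chi(z)=\min\{1,(3z-1)_+\},
\]
where $\delta_j\in(0,1]$ is chosen later. The function $\chi$ is
nondecreasing and $3$-Lipschitz, and $\chi(1-z)=1-\chi(z)$. The seminorm
$\sqrt{q_j}$ is bounded by $C(\mu_j/N_j)^{1/2}\|\cdot\|$, and $\chi_j=1$
where $q_j\ge2$. Therefore
\begin{align}\label{eq:lipchi}
\Lip(\chi_j)\le C\delta_j^{-1}(\mu_j/N_j)^{1/2}.
\end{align}

We extend the Brownian motions $W_k=(W,e_k)$ to negative times by
independent Brownian motions, which we include in $\F_0$. Let
\[
O_k(t)=\int_{-\infty}^t\ee^{-\lambda_k(t-s)}\dd W_k(s),\qquad
O=\sum_kO_ke_k,\qquad \zeta_j(t)=\frac{q_j(O(t))-1}{\delta_j}.
\]
These processes are stationary, and
$\E\zeta_j(t)^2=2N_j^{-1}\delta_j^{-2}$. The following lemma shows that
$q_j$ records the recent noise intensity.

\begin{lemma}\label{lem:var}
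Let $a$ be progressively measurable with $0\le a\le\delta\le1$. Let
$Y(0)=x_0$, and suppose that the coordinates $Y_k=(Y,e_k)$, $k\in I_j$,
satisfy
\[
\dd Y_k+\lambda_kY_k\dd t=\sqrt{1+a}\dd W_k.
\]
Then, for $t_j\le t\le T$,
\[
q_j(Y(t))=q_j(O(t))+\int_0^tw_j(t-s)a(s)\dd s+\rho_j(t),
\]
where $\E|\rho_j(t)|\le C(x_0)(\delta N_j^{-1/2}+N_j^{-1})$.
\end{lemma}

\begin{proof}
The process $\hat Y_k(t)=Y_k(t)+\ee^{-\lambda_kt}(O_k(0)-Y_k(0))$ solves the
same equation and starts at $O_k(0)$. For $t\ge t_j$,
\[
\E|q_j(Y(t))-q_j(\hat Y(t))|\le C(x_0)\mu_j\ee^{-c_*\mu_jt}
\le C(x_0)N_j^{-1}.
\]
By It\^o's formula,
\[
\hat Y_k(t)^2-O_k(t)^2=\int_0^t\ee^{-2\lambda_k(t-s)}
\Big(a\dd s+2\big(\hat Y_k\sqrt{1+a}-O_k\big)\dd W_k\Big).
\]
The It\^o isometry gives $\E(\hat Y_k-O_k)^2\le\delta^2/\lambda_k$, and
hence $\E(\hat Y_k\sqrt{1+a}-O_k)^2\le C\delta^2/\lambda_k$. We multiply the
identity by $2\lambda_k/N_j$ and sum over $k\in I_j$. The stochastic
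integrals are orthogonal, and each has second moment at most
$C\delta^2N_j^{-2}$. Their sum therefore has second moment at most
$C\delta^2N_j^{-1}$.
\end{proof}

As a consequence, the error in reading block $j$ is controlled by a time
average of the error in its input.

\begin{lemma}\label{lem:copy}
In the situation of Lemma \ref{lem:var}, let $z$ be a measurable process
with values in $[0,1]$. Suppose that either $\iota=0$ and $a\le\delta_jz$,
or $\iota=1$ and $a\ge\delta_j(1-z)$. Then, for $t_j\le t\le T$,
\[
|\chi_j(Y(t))-\iota|\le\chi\Big(\int_{t_{j+1}}^tw_j(t-s)z(s)\dd s
+|\zeta_j(t)|+\frac{|\rho_j(t)|}{\delta_j}+\frac C{N_j}\Big).
\]
\end{lemma}

\begin{proof}
Put $v=(q_j(Y(t))-1)/\delta_j$. The left-hand side equals $\chi(v)$ if
$\iota=0$ and $\chi(1-v)$ if $\iota=1$. By Lemma \ref{lem:var}, the argument
of $\chi$ is in both cases at most
\[
\int_0^tw_j(t-s)z(s)\dd s+\int_t^\infty w_j(s)\dd s+|\zeta_j(t)|
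+\frac{|\rho_j(t)|}{\delta_j}.
\]
It remains to use $z\le1$, $t-t_{j+1}\ge t_j/2$ and \eqref{eq:w}.
\end{proof}

In the border case the fluctuation $\zeta_j$ has the same size at every
level, so errors are made at every level. They do not accumulate, because
each block averages over many nearly independent readings of the faster
block above it.

\begin{lemma}\label{lem:correct}
Let $\delta_j=(M/N_j)^{1/2}$ and $m\ge1$. Define stationary processes on
$\R$ by $\xi_{m+1}=0$ and
\[
\xi_j(t)=\chi\Big(\int_0^\infty w_j(s)\xi_{j+1}(t-s)\dd s+|\zeta_j(t)|\Big),
\qquad j=m,\dots,1.
\]
If $M$ is large enough, depending only on $\kappa$ and $C_A$, then
$\E\xi_j(t)\le\frac19$ for all $j\le m$.
\end{lemma}

\begin{proof}
We keep the increments of $W$ on $[0,\infty)$, replace those on
$(-\infty,0]$ by an independent copy, and mark the resulting processes with
a tilde. For $t\ge0$ let $d_j(t)=\E|\xi_j(t)-\tilde\xi_j(t)|$. The variable
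$\tilde\xi_j(t)$ has the law of $\xi_j(t)$ and is independent of
$\xi_j(0)\in[0,1]$. Hence
\[
|\operatorname{Cov}(\xi_j(0),\xi_j(t))|
=|\E[\xi_j(0)(\xi_j(t)-\tilde\xi_j(t))]|\le d_j(t).
\]
The variables $2\lambda_k(O_k(t)^2-\tilde O_k(t)^2)$ are independent and
centered, with $L^2$-norm at most $C\ee^{-\lambda_kt}$. Thus
$\E|\zeta_j(t)-\tilde\zeta_j(t)|\le C\ee^{-c_*\mu_jt}$. Using \eqref{eq:w}
for the part $s>t$ of the integral, we find
\[
d_j(t)\le3\int_0^tw_j(s)d_{j+1}(t-s)\dd s+C\ee^{-c_*\mu_jt}.
\]
So $D_j=\int_0^\infty d_j(t)\dd t$ satisfies $D_j\le3D_{j+1}+C/\mu_j$ and
$D_{m+1}=0$. Since $\mu_{j+1}\ge M\mu_j$, it follows that $D_j\le C/\mu_j$.
For $U_j=\int_0^\infty w_j(s)\xi_{j+1}(-s)\dd s$ we obtain
\[
\operatorname{Var}U_j
\le\int_0^\infty\!\!\int_0^\infty w_j(s)w_j(s')d_{j+1}(|s-s'|)\dd s\dd s'
\le2\|w_j\|_\infty D_{j+1}\le\frac CM.
\]
Suppose that $\E U_j=\E\xi_{j+1}(0)\le\frac19$. Since $\chi$ vanishes on
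$(-\infty,\frac13]$ and $\E\zeta_j(0)^2=2/M$, Chebyshev's inequality gives
\[
\E\xi_j(0)\le P(U_j>\tfrac29)+P(|\zeta_j(0)|>\tfrac19)\le\frac CM.
\]
For large $M$ this is at most $\frac19$, and downward induction completes
the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:opt}]
\emph{(i)} Choose $\theta\in(\kappa,\beta)$. Since $A^{-\theta/2}$ is
Hilbert--Schmidt, $(F,G)$ satisfies Assumption \ref{as:hol}, and Lemma
\ref{lem:comp} gives a solution. Let $\hat G=(GG^*)^{1/2}$. The square root
is Lipschitz continuous in the operator norm on self-adjoint operators
$\ge\nu^2I$. So $(F,\hat G)$ satisfies Assumptions \ref{as:ell} and
\ref{as:hol}. If $X$ is any solution, then
$\dd\hat W=\hat G(X)^{-1}G(X)\dd W$ defines a cylindrical Wiener process by
L\'evy's theorem, and $X$ solves the equation with $\hat G$ and $\hat W$.
Theorem \ref{th:uniq} determines its law.

\emph{(ii)} Take $M$ and $\delta_j$ as in Lemma \ref{lem:correct}, and
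choose $j_0$ with $\delta_{j_0}\le\eps$ and $t_{j_0}\le T$. Set
\[
G(x)e_k=\sqrt{1+\delta_j\chi_{j+1}(x)}\;e_k\qquad
\text{for }k\in I_j,\ j\ge j_0,
\]
and $G(x)e_k=e_k$ for all other $k$. Let $r=\|x-y\|$. By \eqref{eq:lipchi},
for $k\in I_j$,
\[
\|(G(x)-G(y))e_k\|\le C(M)\mu_j^{-\kappa/2}\min\{1,\mu_j^{1/2}r\}
\le C(M)r^\kappa .
\]
As $G$ is diagonal, it is $\kappa$-H\"older continuous. Since
$N_j=\mu_j^\kappa$, we also have, for $0<\theta<1$,
\[
\|A^{-\theta/2}(G(x)-G(y))\|_{\HS}^2
\le C(M)\sum_j\mu_j^{-\theta}\min\{1,\mu_jr^2\}\le C(M,\theta)r^{2\theta}.
\]

Fix $x_0\in H$, $\iota\in\{0,1\}$ and $m\ge j_0$. In the definition of $G$
we replace $\chi_j$ by the constant $\iota$ for all $j>m$. The modified
equation has a solution $Y_m$. Indeed, the coordinates outside
$I_{j_0},\dots,I_{m-1}$ are Ornstein--Uhlenbeck processes, and each of these
blocks is given by stochastic integrals in terms of the block above it. Let
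\[
z_j(t)=|\chi_j(Y_m(t))-\iota|\quad(j_0\le j\le m),\qquad z_{m+1}=0.
\]
Lemmas \ref{lem:var} and \ref{lem:copy} apply to block $j$ with
$\delta=\delta_j$ and $z=z_{j+1}$. In particular,
$\E|\rho_j(t)|/\delta_j\le C(x_0)N_j^{-1/2}$. We compare the bound in Lemma
\ref{lem:copy} with the definition of $\xi_j$. Since $\xi_{j+1}\ge0$ and
$\chi$ is nondecreasing and $3$-Lipschitz, the numbers
$b_j=\sup_{t_j\le t\le T}\E(z_j(t)-\xi_j(t))_+$ satisfy
\[
b_j\le3b_{j+1}+C(x_0)N_j^{-1/2},\qquad b_{m+1}=0.
\]
Because $3M^{-1/2}\le\frac12$, this gives $b_j\le2C(x_0)N_j^{-1/2}$. By
Lemma \ref{lem:correct} we can fix $j$, depending on $x_0$ but not on
$\iota$, such that
\[
\E|\chi_j(Y_m(T))-\iota|\le\tfrac19+2C(x_0)N_j^{-1/2}\le\tfrac14
\qquad\text{for all }m\ge j.
\]
For each $k$, the modified coefficient agrees with $G$ on $e_k$ when $m$ is
large. By Lemma \ref{lem:comp}\,(ii) a subsequence of $(Y_m)$ converges in
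law to a solution $X_\iota$ of \eqref{eq:SPDE}. Since $\chi_j$ is bounded
and continuous,
\[
\E\chi_j(X_0(T))\le\tfrac14,\qquad \E\chi_j(X_1(T))\ge\tfrac34 .
\]
Thus $X_0$ and $X_1$ have different laws.

\emph{(iii)} The number $\omega=\frac{\beta(1-\kappa)}{2\kappa(1-\beta)}$
lies in $(0,\frac12)$ because $\beta<\kappa$. Take $\delta_j=N_j^{-\omega}$,
with $M$ so large that $M^{1/2-\omega}\ge6$, and set
\[
g(x)=\sqrt{1+a(x)},\qquad a(x)=\sup_{j\ge j_0}\delta_j\chi_{j+1}(x).
\]
Here $\delta_{j_0}\le\eps$ and $t_{j_0}\le T$, and $j_0$ will be enlarged
below. By \eqref{eq:lipchi} and $0\le\chi_{j+1}\le1$, the $\beta$-H\"older
constant of $\delta_j\chi_{j+1}$ is at most
\[
\delta_j\Lip(\chi_{j+1})^\beta
\le C(M)\delta_j^{1-\beta}(\mu_j/N_j)^{\beta/2}=C(M).
\]
So $g$ is $\beta$-H\"older continuous.

We first construct a solution with a high noise level. By Lemma
\ref{lem:comp} the equation with $\max(a,\delta_m)$ in place of $a$ has a
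solution $Y_m$. Let $z_j=1-\chi_j(Y_m)$ for $j_0\le j\le m$, and
$z_{m+1}=0$. Then $\max(a(Y_m),\delta_m)\ge\delta_j(1-z_{j+1})$, so Lemmas
\ref{lem:var} and \ref{lem:copy} apply with $\delta=1$ and $\iota=1$. Using
$\chi(v)\le3v$ for $v\ge0$, we see that $b_j=\sup_{t_j\le t\le T}\E z_j(t)$
satisfies
\[
b_j\le3b_{j+1}+CN_j^{\omega-1/2},\qquad b_{m+1}=0.
\]
Hence $b_j\le2CN_j^{\omega-1/2}$. As $\delta_m\to0$, Lemma
\ref{lem:comp}\,(ii) gives a solution $X_1$ of \eqref{eq:SPDE} with
\begin{align}\label{eq:high}
\lim_{j\to\infty}\E\chi_j(X_1(T))=1.
\end{align}

For the second solution let $Z(t)=\int_0^tE(t-s)\dd W(s)$ and
\[
Q_j(t)=q_j(Z(t))-\E q_j(Z(t)).
\]
We have $\E q_j(Z(t))\le1$. The coordinates of $Z$ are independent, and all
$L^p$-norms, $2\le p<\infty$, are equivalent on the second Wiener chaos.
Therefore
\[
\|Q_j(t)\|_{L^p}\le C(p)N_j^{-1/2},\qquad
\|Q_j(t)-Q_j(s)\|_{L^p}\le C(p)N_j^{-1/2}(\mu_j|t-s|)^{1/2}.
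\]
For $p>2$ we apply Kolmogorov's theorem on $\lceil T\mu_j\rceil$ intervals
of length $\mu_j^{-1}$. With Markov's inequality this gives
\[
P\Big(\sup_{t\le T}q_j(Z(t))>1+\tfrac13\delta_j\Big)
\le C(p,T)\,\mu_jN_j^{-p(1/2-\omega)}.
\]
For large $p$ the right-hand side is summable in $j$. We choose $j_0$ so
large that, with probability at least $\frac12$, the path $Z$ belongs to the
closed set
\[
\mathcal C=\{y\in C([0,T];H):\ \chi_j(y(t))=0
\text{ for all }j>j_0,\ t\le T\}.
\]
Since $q_j(\Pi_nx)\le q_j(x)$, we have $g(\Pi_nZ(t))=1$ for all $n$ and $t$
on this event. By induction over the time steps, $Y_{n,\tau}=Z$ on the same
event. Lemma \ref{lem:comp}\,(iii) and the portmanteau theorem give a
solution $X_0$ with $P(X_0\in\mathcal C)\ge\frac12$. Then
$\E\chi_j(X_0(T))\le\frac12$ for all $j>j_0$. By \eqref{eq:high} the laws of
$X_0$ and $X_1$ differ.
\end{proof}

\begin{remark}
We have not decided whether a scalar coefficient can produce nonuniqueness
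at $\beta=\kappa$. Nor have we determined the threshold for spatially
coloured noise, where $GG^*$ is bounded below only by a negative power of
$A$.
\end{remark}

\end{document}
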